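\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Pr}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\title{Analyticity of the percolation density\\ on all quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Bernoulli bond percolation on an arbitrary quasi-transitive graph, we show that the percolation density, the truncated connectivity functions and the truncated susceptibility are analytic throughout $(p_c,1]$. Among transitive graphs, this was known under the assumption of polynomial growth or non-amenability. The same argument proves Pete's conjecture that, for every $p>p_c$, the number of edges between a finite cluster and the infinite clusters has an exponential tail.
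\end{abstract}

\section{Introduction}

The percolation density of a quasi-transitive graph has no singularity above $p_c$. This is our main result. It extends the theorem of Georgakopoulos \& Panagiotis \cite{GP} for $\Z^d$, and it needs no assumption on growth, amenability or the shape of cutsets.

\subsection{Background and motivation}

Let $G$ be an infinite, connected, locally finite graph whose edges are open independently with probability $p$. Write $C_o$ for the open cluster of a vertex $o$. The \emph{percolation density} is $\theta_o(p)=\Pr_p(|C_o|=\infty)$, and $p_c$ is the infimum of the parameters at which it is positive. A point where $\theta_o$ fails to be analytic signals a phase transition, and one would like to know that $p_c$ is the only such point.

Kesten \cite{Ke81} raised this question for $\Z^d$, and it was settled in \cite{GP}. That paper also treats planar lattices, as well as parameters close to $1$ on finitely presented one-ended Cayley graphs. Two large classes of transitive graphs have been handled since. Hermon \& Hutchcroft \cite{HH} proved analyticity on $(p_c,1]$ in the non-amenable case, where the volume of a finite cluster has an exponential tail. Martineau \& Panagiotis \cite{MP} proved it for polynomial growth, where one can renormalise and minimal cutsets are coarsely connected. Neither approach applies to amenable graphs of superpolynomial growth, such as Cayley graphs of lamplighter groups or of groups of intermediate growth.

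Recently Diskin, Easo, Radhakrishnan, Sudakov \& Tassion \cite{DERST} proved supercritical sharpness for all transitive graphs: the probability that $n\le |C_o|<\infty$ decays exponentially in the isoperimetric profile. On an amenable graph this is slower than exponential in $n$, so Kesten's method \cite{Ke81} does not turn it into analyticity.

A related problem concerns the number $\phi$ of edges that join $C_o$ to an infinite cluster. Pete \cite{Pete} showed that on $\Z^d$, when $C_o$ is finite, $\phi$ has an exponential tail. He conjectured the same for transitive graphs \cite[Conjecture 12.32]{PeteBook}. The case of polynomial growth is proved in \cite{MP}. The general case is recorded as open by Diskin, Lichev, Radhakrishnan, Sudakov \& Verhoeven \cite{DLRSV}, who found a way around it in their proof of anchored isoperimetry.

\subsection{Summary of results}

A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits of vertices.

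\begin{theorem}\label{main}
For Bernoulli bond percolation on any infinite, connected, locally finite, quasi-transitive graph, the following functions of $p$ are analytic on $(p_c,1]$:
\begin{enumerate}[(i)]
\item the percolation density $\theta_o$;
\item for every finite vertex set $T$, the probability that the clusters induce a prescribed partition of $T\cup\{\infty\}$, where the infinite clusters are counted as a single cluster containing $\infty$;
\item the truncated susceptibility $\chi^f=\Ex_p(|C_o|;\,|C_o|<\infty)$.
\end{enumerate}
\end{theorem}

Item (ii) includes the truncated $k$-point functions. When the infinite cluster is unique, as it is on amenable graphs, it also gives the untruncated ones. The interval cannot be enlarged, since $\theta_o$ vanishes below $p_c$. Some homogeneity is necessary as well, since \cite{GP} contains a tree whose percolation density is nowhere analytic on $(p_c,1]$. We do not treat site percolation or long-range models.

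\begin{theorem}\label{repulsion}
For every graph as in Theorem~\ref{main} and every $p>p_c$, there is $c>0$ such that $\Pr_p(|C_o|<\infty,\ \phi\ge n)\le e^{-cn}$ for all $n\ge1$.
\end{theorem}

\subsection{Proof ideas}

Couple percolation at two nearby parameters $p<q$ and contract the $p$-clusters. Call a $q$-open edge \emph{essential} if it then lies on a self-avoiding path from $o$ to infinity. Given both configurations, the probability that $o\con\infty$ at an intermediate parameter is a polynomial whose degree is at most the number of essential edges. It therefore suffices to show that this number has an exponential tail (Section~\ref{sec basic}).

For this we use a third parameter $a<p$, whose clusters we call \emph{atoms}. We select some large atoms on the essential paths as \emph{landmarks}, and take a smallest cut separating landmarks that lie in different $p$-clusters. Every essential edge is joined to this cut through small atoms. Three facts show that the cut is unlikely to have a large size $N$.
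\begin{enumerate}[(a)]
\item Finite atoms strung together by $q$-open edges are subcritical in a strong sense (Sections~\ref{sec atoms} and~\ref{sec net}). Their thick parts are so improbable that we can sum over all positions for them. Their thin parts are improbable whatever has been revealed before. It follows that there are only $e^{O(N)}$ possible positions for the landmarks and the cut.
\item Except with probability $e^{-MN}$, where $M$ is as large as we wish, the two sides of the cut can be joined in order $N$ disjoint ways by opening boundedly many edges (Section~\ref{sec short}).
\item All these connections must fail at parameter $p$. This has probability $e^{-c_1N}$ with a very small $c_1$, which cannot pay for the count in (a). However, once the atoms are known, the landmarks can be listed from large to small, each being found near a smallest cut between earlier ones. The number of such lists is at most $e^{c_1N/2}$ on average (Section~\ref{sec small}).
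\end{enumerate}

Two recent results are crucial. One is the bound of Easo, Severo \& Tassion \cite{EST} on the number of minimal cutsets. The other is the argument of \cite{DERST}, which we need for two sets instead of one set and infinity; this version is proved in the Appendix, by their method. Smallest cuts are also used to reduce entropy in \cite{DLRSV}, for a different counting problem. Our complex analysis follows \cite{Ke81,GP}.

\section{The setup}

From now on $G=(V,E)$ is as in Theorem~\ref{main} and has maximum degree $\Delta$. We assume $p_c<1$, as otherwise there is nothing to prove. The edges carry independent uniform labels in $[0,1]$. An edge is \emph{$t$-open} if its label is at most $t$, and \emph{$t$-closed} otherwise. The set of $t$-open edges is $\omega_t$, and its law is $\Pr_t$.

We work in a finite set $\Lambda\subset V$ such that every component of $G-\Lambda$ is infinite. Such sets exhaust $V$. The \emph{outer $t$-cluster} consists of $V\setminus\Lambda$ and all vertices joined to it by $t$-open paths. The remaining $t$-clusters lie in $\Lambda$ and are called \emph{inner}.

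The positive constants $c,C$ may change from line to line, while numbered constants stay fixed. No constant depends on $\Lambda$.

\section{Definitions and preliminaries}

We write $B(x,r)$ for the ball of radius $r$ around $x$, $\partial S$ for the set of edges with exactly one endvertex in $S$, and $V(F)$ for the set of endvertices of an edge set $F$. For disjoint $L,R\subset V$, let $\cut(L,R)$ be the least size of an edge set meeting every $L$--$R$ path. For finite $W\subset V$, let
\[\Phi(W)=\min\{|\partial S| : W\subseteq S\subset V,\ S\text{ finite}\}.\]
We use the Harris and BK inequalities as in \cite{Grimmett}.

\subsection{Growth and isoperimetry}

By the theorems of Gromov and Trofimov (see \cite[Theorem 5.11]{Woess}), one of the following holds.
\begin{itemize}
\item $|B(x,r)|\ge cr^4$ for all $x$ and $r$. We then call $G$ \emph{high-dimensional}.
\item $G$ is quasi-isometric to a nilpotent Cayley graph, and $|B(x,r)|\asymp r^D$ for an integer $D\le3$. We then call $G$ \emph{low-dimensional}.
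\end{itemize}
In the second case $D\ge2$ because $p_c<1$, and $D=2$ means that $G$ is quasi-isometric to $\Z^2$. In a quasi-transitive graph, growth at least $cr^d$ implies $|\partial S|\ge c|S|^{1-1/d}$ for all finite $S$ (Coulhon and Saloff-Coste; see \cite[Theorem 4.18]{Woess}). Hence
\begin{equation}\label{iso}
\Phi(W)\ge c|W|^{3/4}\ \text{ in high dimensions},\qquad \Phi(W)\ge c|W|^{1-1/D}\ \text{ in low dimensions}.
\end{equation}
When $D=2$ we also have
\begin{equation}\label{diam}
\Phi(W)\ge c\diam(W)\quad\text{for connected }W.
\end{equation}
Indeed, the image of $W$ in $\Z^2$ is coarsely connected, so it contains $c\diam(W)-C$ points whose first coordinates, say, are pairwise far apart. The vertical rays from these points pull back to disjoint infinite paths starting in $W$.

\subsection{Bonds and cuts}

A \emph{bond around $x$} is an inclusion-minimal set of edges separating $x$ from infinity.

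\begin{theorem}[Easo, Severo \& Tassion \cite{EST}]\label{EST}
If $\inf_x\theta_x(p)>0$ for some $p<1$, then there is $C$ such that, for all $x$ and $n$, there are at most $C^n$ bonds around $x$ with $n$ edges.
\end{theorem}

The \emph{cells} of a finite edge set $\Pi$ are the components of $G-\Pi$. For a finite cell $S$, let $\bar S$ be the union of $S$ with the finite components of $G-S$, and put $\beta(S)=\partial\bar S$. This is a bond around every vertex of $S$, and $\beta(S)\subseteq\partial S\subseteq\Pi$. For an infinite cell put $\beta(S)=\emptyset$. Note that $\sum_S|\beta(S)|\le2|\Pi|$.

\begin{lemma}\label{cells}
If $S,S'$ are distinct cells, not both infinite, then every $S$--$S'$ path meets $\beta(S)\cup\beta(S')$.
\end{lemma}
\begin{proof}
Let $S$ be finite. If $S'$ is disjoint from $\bar S$, the path meets $\beta(S)$. Otherwise $S'$ lies in a finite component of $G-S$. Then $S$, together with an infinite component of $G-S$, is an infinite connected set avoiding $S'$. So $S$ is disjoint from $\overline{S'}$, and the path meets $\beta(S')$.
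\end{proof}

\begin{lemma}\label{two sides}
Let $S_1,\dots,S_m$ be disjoint vertex sets with $V\setminus S_m$ finite, and let $\Pi$ be a smallest edge set meeting every path between two different $S_i$. Then the $S_i$ can be divided into two sides, with unions $L$ and $R$, so that $|\Pi|\le4\cut(L,R)$.
\end{lemma}
\begin{proof}
Let $\lambda_i=\cut(S_i,\bigcup_{j\ne i}S_j)$, so that $|\Pi|\le\sum_i\lambda_i$. The Lov\'asz--Cherkassky theorem \cite{Lov,Che} concerns a finite multigraph with a set of terminals, in which all other vertices have even degree. It states that the maximum number of edge-disjoint paths between distinct terminals is half the sum, over the terminals, of the smallest cut separating that terminal from the others. Contract each $S_i$ and double every edge. We obtain $\sum_i\lambda_i$ paths between different $S_i$, using each edge of $G$ at most twice. A random division separates the ends of half of them on average.
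\end{proof}

\subsection{Disconnection probabilities}

\begin{proposition}\label{disc}
For every $t>p_c$ there is $c>0$ such that
\begin{enumerate}[(i)]
\item $\Pr_t(L\ncon R)\le2e^{-c\cut(L,R)}$ whenever $L,R$ are disjoint and $V\setminus R$ is finite;
\item $\Pr_t(W\ncon\infty)\le e^{-c\Phi(W)}$ for every finite $W$.
\end{enumerate}
\end{proposition}

For transitive graphs, (ii) is contained in \cite[Theorem 2]{DERST}. The proof is in the Appendix.

\section{The basic technique}\label{sec basic}

Fix $p<q$ and a non-empty set $T\subseteq\Lambda$. We refer to the outer $p$-cluster and the inner $p$-clusters as \emph{classes}. A class is \emph{terminal} if it is the outer one or meets $T$. Let $Q$ be the multigraph whose vertices are the classes and whose edges are the $q$-open edges between distinct classes.

\begin{definition}
An edge of $Q$ is \emph{essential} if it lies on a self-avoiding path of $Q$ between two distinct terminal classes. The set of essential edges is denoted by $A(T)$.
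\end{definition}

Most of the paper is devoted to the following estimate.

\begin{theorem}\label{tail}
For every $p\in(p_c,1)$ there is $q\in(p,1)$, and for $q=1$ there is $p\in(p_c,1)$, with the following property. For every $k$ there are $c,C$ such that
\[\Pr(|A(T)|\ge n)\le Ce^{-cn}\]
for all $n$, all $\Lambda$, and all $T\subseteq\Lambda$ with $1\le|T|\le k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} (i) and (ii), assuming Theorem~\ref{tail}]
It suffices to prove (ii). Let $f_\Lambda(t)$ be the probability that the $t$-clusters induce the prescribed partition of $T\cup\{\infty\}$, with $\infty$ placed in the outer cluster. This is a polynomial in $t$. As $\Lambda\uparrow V$ it converges on $[0,1]$ to the function $f$ in the statement.

Take $p,q$ as in Theorem~\ref{tail} and $t\in[p,q]$. Given $\omega_p$ and $\omega_q$, the edges of $\omega_q\setminus\omega_p$ are $t$-open independently with probability $u=(t-p)/(q-p)$, and only the essential ones affect the partition. Thus
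\begin{equation}\label{poly}
f_\Lambda(t)=\Ex\sum_{F\subseteq A(T)}\mathbf 1\{\omega_p\cup F\text{ induces the partition}\}\;u^{|F|}(1-u)^{|A(T)|-|F|}.
\end{equation}
Both sides are polynomials, so this holds for complex $t$ too. The sum has modulus at most $(|u|+|1-u|)^{|A(T)|}$. Hence $|f_\Lambda|\le\Ex e^{h|A(T)|}$ on the ellipse
\[\Omega_h=\{z\in\mathbb C:|z-p|+|z-q|<e^h(q-p)\}.\]
For small $h>0$ this bound is uniform in $\Lambda$. By Vitali's theorem, $f_\Lambda$ converges on $\Omega_h$ to a holomorphic function, which agrees with $f$ on $\Omega_h\cap[0,1]$. Every point of $(p_c,1]$ lies in such an ellipse.
\end{proof}

\section{Families of finite clusters}\label{sec atoms}

Fix a compact interval $I\subset(p_c,1)$ and $a_0\in(p_c,\min I)$, and let $a\in I$. In this section and the next, constants are uniform in $a\in I$.

The outer and inner $a$-clusters are called \emph{atoms}. The atom of $x$ is $K(x)$, and the outer atom is $K_\infty$. A set of vertices is \emph{separated} if its elements lie in distinct inner atoms.

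We want to show that many large inner atoms are jointly improbable. The difficulty is that adjacent atoms share their closed boundary. The next lemma bounds the resulting loss. Its proof is an adaptive form of a sprinkling argument from \cite[Section 2]{DERST}.

\begin{lemma}\label{pieces}
There is $C_0\ge1$ with the following property. Let $X\subset V$ be finite. For $1\le i\le m$ let $x_i\in X$ and $Y_i\subseteq V$, where $Y_i\cap Y_j=\emptyset$ whenever $i\ne j$ and $x_i=x_j$. Put $W_i=K(x_i)\cap Y_i$. Call an edge between $W_i$ and $\bigcup_{x\in X}K(x)\setminus W_i$ a \emph{contact} of $W_i$, and let $\sigma$ be the sum over $i$ of the number of contacts of $W_i$. Then for all $u\ge1$,
\[\Pr\Big(X\text{ is separated and }\sum_i\Phi(W_i)-C_0\sigma\ge u\Big)\le Ce^{-cu}.\]
\end{lemma}
\begin{proof}
Reveal the atoms of $X$ one after another. Each query asks whether a new edge is $a$-open, and is made from an endvertex already known to be in the current atom. We stop if $X$ turns out not to be separated. Take independent copies $0,1,\dots,m$ of the labels. A query made from a vertex of $W_i$ is answered from copy $i$, and all other queries from copy $0$. No edge is queried twice, so the outcome has the correct law.

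Fix integers $v\ge1$ and $s\ge0$. Let $\mathcal E$ be the event that $X$ is separated, $\sum_i\Phi(W_i)=v$ and $\sigma=s$. Condition on a sequence of answers for which $\mathcal E$ occurs. In copy $i$ we have only read edges incident with $W_i$. Every edge of $\partial W_i$ that is not a contact was read from copy $i$ and found $a$-closed.

Let $\Psi_i$ be the number of edges from $W_i$ to the infinite $a_0$-clusters of $G-W_i$ in copy $i$. These variables are conditionally independent, and by Proposition~\ref{disc},
\[\Ex(1-a_0)^{\Psi_i}=\Pr_{a_0}(W_i\ncon\infty)\le e^{-c\Phi(W_i)}.\]
By Markov's inequality, $\sum_i\Psi_i\ge c'v$ with conditional probability at least $c''$, for some constants $c',c''>0$. Independently, with probability at least $(1-a_0/a)^s$, all contacts of $W_i$ are $a_0$-closed in copy $i$, for every $i$. Suppose that both events occur. Then $W_i$ avoids the infinite $a_0$-clusters of copy $i$.

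Call a query \emph{risky} if it is answered from a copy $i\ge1$ and its edge has exactly one endvertex in an infinite $a_0$-cluster of that copy. In the situation just described there were at least $c'v-s$ risky queries. At most $s$ of them were answered `open', as such an edge must be a contact.

Now condition instead on the $a_0$-configurations of all the copies. Each risky query is answered `open' with probability at least $a-a_0$, whatever the earlier answers were. A Chernoff bound gives
\[c''(1-a_0/a)^s\,\Pr(\mathcal E)\le e^s\big(1-(a-a_0)/2\big)^{c'v-s}.\]
Thus $\Pr(\mathcal E)\le Ce^{-cv+Cs}$. It remains to sum over $v\ge u+C_0s$ and over $s$, with $C_0$ large.
\end{proof}

Let $x$ lie in an inner atom, and let $\rad(x)=\max\{d(x,y):y\in K(x)\}$. The \emph{layers} of $x$ are the sets $\{y\in K(x):d(x,y)=i\}$ for $0\le i\le\rad(x)$. Define
\[\ell(x)=\begin{cases}\rad(x)+1&\text{in high dimensions,}\\ 1+\lfloor\log_2|K(x)|\rfloor&\text{in low dimensions.}\end{cases}\]
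In both cases there is a constant $J$ such that
\begin{equation}\label{leap}
|B(x,\rad(x)+1)|\le J^{\ell(x)}.
\end{equation}

\begin{lemma}\label{sizes}
For every $M$ there is $C$ such that, for every $n\ge1$ and every set $X$ of at most $n$ vertices, the following holds with probability at least $1-e^{-Mn}$. If $X$ is separated, then
\begin{enumerate}[(i)]
\item $\sum_{x\in X}|K(x)|^{1/8}\le Cn$;
\item if moreover $G$ is high-dimensional and $\sum_{x\in X}\ell(x)\le n$, then for every $w\ge1$ the vertices of $X$ have in total at most $Cw^{-1/4}n$ layers of size greater than $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{slab} is a union of consecutive layers of one vertex. A \emph{system} consists of a set $X'\subseteq X$ and disjoint slabs of vertices of $X'$. For (i) we use only systems of whole atoms, and for (ii) only systems with at most $n$ layers available in total. A system is described by $X'$ and intervals of radii, and there are at most $C^n$ such descriptions. By Lemma~\ref{pieces} applied to $X'$, with probability at least $1-e^{-Mn}$ every system with $X'$ separated satisfies
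\begin{equation}\label{system}
\sum_W\Phi(W)-C_0\sigma\le Cn.
\end{equation}
Assume this, and assume that $X$ is separated.

Suppose that a system has $m$ slabs with sizes in $[s,2s)$. Suppose also that each has $\Phi(W)\ge\varphi$ and sends at most $\varphi/(4C_0)$ edges to the rest of its own atom. Keep each vertex of $X'$, along with these slabs, independently with probability $\delta=\varphi/(8C_0\Delta s)\le1$. For the resulting system, the left side of \eqref{system} has expectation at least
\[\delta m\,(\varphi-\varphi/4-C_0\cdot\delta\cdot2\Delta s)=\delta m\varphi/2.\]
Therefore
\begin{equation}\label{select}
m\le Cns/\varphi^2.
\end{equation}

(i) We claim that at most $Cns^{-1/6}$ of the atoms have size in $[s,2s)$. Summing over dyadic $s$ then gives (i). Unless $D=2$, the claim follows from \eqref{select} with $\varphi=cs^{2/3}$. If $D=2$, the same argument handles the atoms of diameter at least $s^{2/3}$, by \eqref{diam}. Let $m$ be the number of remaining atoms of this size. By quadratic growth, each is adjacent to at most $Cs^{4/3}/s$ others among them. So $cms^{-1/3}$ of them are pairwise non-adjacent. For these, $\sigma=0$ and $\sum\Phi\ge cms^{1/6}$, and \eqref{system} gives the claim.

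(ii) Call a slab $W$ \emph{tight} if the layers immediately before and after it together contain at most $\eta|W|^{3/4}$ vertices. We choose the constant $\eta$ so small that \eqref{select} applies to tight slabs with $\varphi=cs^{3/4}$. Then any family of disjoint tight slabs has at most $Cns^{-1/2}$ members with size in $[s,2s)$.

Start from a layer of size greater than $w$, and repeatedly add the adjacent layers on both sides until the slab is tight. This terminates because the atom is finite. Each addition increases $|W|^{1/4}$ by at least a constant. So the final slab has more than $w$ vertices and at most $C|W|^{1/4}$ layers. By the Vitali covering lemma for intervals, some disjoint subfamily of these slabs contains at least a third as many layers as their union. The number of layers of size greater than $w$ is thus at most $C\sum_s ns^{-1/2}s^{1/4}\le Cnw^{-1/4}$, where $s$ ranges over the powers of $2$ above $w/2$.
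\end{proof}

\section{Networks of atoms}\label{sec net}

Lemma~\ref{sizes} concerns a fixed set $X$. We now pass to atoms that are found by following $q$-open edges, where $q$ is slightly larger than $a$.

\subsection{Skeletons and networks}

\begin{definition}
A \emph{skeleton} on a finite set $X\subset V$ is a finite rooted forest in which every node $v$ has a \emph{position} $x_v\in V$. It is obtained from one root at each vertex of $X$ by applying the following operations to existing nodes $v$.
\begin{itemize}
\item A \emph{step} adds a child at a neighbour of $x_v$.
\item A \emph{jump} adds a child at each vertex of $V(F)$, where $F$ is a bond around $x_v$.
\item A \emph{leap of order} $j\ge1$ adds a child inside a ball around $x_v$ that has at most $J^j$ vertices.
\end{itemize}
The \emph{size} of a skeleton is its number of nodes, where a node added by a leap of order $j$ is counted $j$ times. Let $\F_n(X)$ be the family of all subsets of the position sets of skeletons on $X$ of size at most $n$.
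\end{definition}

There are at most $C^n$ choices for the underlying ordered forest together with the types and orders of the operations. Given these, there are at most $C^n$ choices of positions, by Theorem~\ref{EST}. Hence
\begin{equation}\label{count}
|\F_n(X)|\le C^n,
\end{equation}
where $C$ depends only on $G$. Each member of $\F_n(X)$ has at most $n$ elements.

\begin{definition}
A \emph{network} on $X$ is a skeleton on $X$ with a set of \emph{marked} nodes, such that
\begin{itemize}
\item the marked nodes are positioned in distinct inner atoms;
\item every leap goes from a marked node $v$ to a marked node $u$, has order $\ell(x_v)$, and $x_u$ is joined to $K(x_v)$ by a $q$-open edge;
\item at most two leaps start at any node.
\end{itemize}
Its \emph{cost} is the number of nodes not added by leaps. Its \emph{weight} is $\sum(\ell(x_v)+|K(x_v)|^{1/8})$, summed over the marked nodes.
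\end{definition}

By \eqref{leap}, any $q$-open edge leading from the atom of a marked node to a new inner atom can be used for a leap. Leaps cost nothing. The next proposition says that they nevertheless cannot add much weight.

\begin{proposition}\label{network}
There are $\varepsilon_0>0$ and $C_1\ge1$ such that, if $a<q\le a+\varepsilon_0$, then for every finite $X$ the random variable
\[Z(X)=\sup\,(\mathrm{weight}/C_1-\mathrm{cost})^+,\]
with the supremum over all networks on $X$, satisfies $\Ex e^{Z(X)}\le2$.
\end{proposition}
\begin{proof}
Sums below run over marked nodes. The \emph{length} of a network is its cost plus $\sum\ell(x_v)$. If the length is at most $n$, then the marked positions form a member of $\F_{2n}(X)$ with at most $n$ elements.

Split $\ell=\ell'+\ell''$ as follows, for a constant $w$. In high dimensions, $\ell'(x)$ is the number of layers of size at most $w$. In low dimensions, $\ell'=\min(\ell,w)$. Apply Lemma~\ref{sizes} with a union bound over $\F_{2n}(X)$, and then take $w$ large. We find that, with probability at least $1-e^{-n}$, every network of length at most $n$ satisfies
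\begin{equation}\label{thick}
\sum|K(x_v)|^{1/8}\le C_2n\qquad\text{and}\qquad\sum\ell''(x_v)\le n/4.
\end{equation}
(In low dimensions the second inequality follows from the first.)

Next, there is $\lambda>0$ such that, conditionally on any previously revealed inner atoms not containing $x$,
\begin{equation}\label{thin}
\Ex\big(e^{\lambda\ell'(x)};\ K(x)\text{ is inner}\big)\le2.
\end{equation}
This is clear in low dimensions. In high dimensions, reveal the cluster of $x$ inside $B(x,0),B(x,1),\dots$ in turn. If layer $i$ has size at most $w$, then the cluster inside $B(x,i)$ has between $1$ and $w$ vertices at distance $i$ from $x$. Each time the latter happens, the cluster stops growing with conditional probability at least $(1-a)^{\Delta w}$. So $\ell'(x)$ is dominated by a geometric variable, which gives \eqref{thin}.

For a network let $P=\prod\Delta|K(x_v)|$, with one factor for each leap, $v$ being the node where it starts. Put $\varepsilon=(q-a)/(1-a)$. We claim that
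\begin{equation}\label{moment}
\Ex\sum P^{-1}\exp\Big(\lambda\sum\ell'(x_v)\Big)\le C_3^{\,b+m}\varepsilon^m,
\end{equation}
where the outer sum is over the networks on $X$ with cost $b$ and $m$ leaps, and $C_3\ge2$ depends only on $G$.

To see this, first choose the ordered forest, the types of the operations and the marks, in at most $C^{b+m}$ ways. Then choose the positions, parents before children, revealing the atom of each marked node when its position is chosen. The steps and jumps contribute at most $C^b$ choices. A leap from $v$ is specified by an edge of $\partial K(x_v)$, and the number of such edges is cancelled by a factor of $P^{-1}$. Each marked node contributes at most $2$, by \eqref{thin}. Finally, the $m$ edges used by leaps are distinct and $a$-closed. Given $\omega_a$, they are all $q$-open with probability $\varepsilon^m$. This proves \eqref{moment}.

Now consider a network of length exactly $n$ that satisfies \eqref{thick} and has cost at most $\eta n$, where $\eta\le1/4$. It has $\sum\ell'(x_v)\ge n/2$. For a large enough constant $\rho$, \eqref{thick} also gives
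\[\log P\le m\log(\Delta\rho)+2\sum_{|K(x_v)|>\rho}\log|K(x_v)|\le m\log(\Delta\rho)+\lambda n/8.\]
By \eqref{moment} and Markov's inequality, such a network exists with probability at most
\[e^{-3\lambda n/8}\sum_{b\le\eta n}C_3^{\,b}\sum_{m\ge0}(C_3\Delta\rho\,\varepsilon)^m\le Ce^{-\lambda n/4},\]
provided that $\eta$ and $\varepsilon_0$ are small enough.

Take a union bound over all $n\ge n_0$. With probability at least $1-Ce^{-cn_0}$, every network has length at most $\max(n_0,\mathrm{cost}/\eta)$, and hence, by \eqref{thick}, weight at most $C(\mathrm{cost}+n_0)$. The proposition follows by taking $C_1$ to be a large multiple of this $C$.
\end{proof}

\subsection{The region reached through small atoms}

From now on $a<q\le a+\varepsilon_0$. For $s\ge2$, call an inner atom \emph{$s$-small} if it has fewer than $s$ vertices. Let $\Gamma_s(X)$ be the set of vertices that can be reached from $X$ by a $q$-open path all of whose vertices lie in $s$-small atoms. This set is a union of atoms.

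\begin{lemma}\label{region}
For all finite $X$ and all $s\ge2$ we have $|\Gamma_s(X)|\le e^{C\log^2s}\,(|X|+Z(X))$.
\end{lemma}
\begin{proof}
Arrange the atoms of $\Gamma_s(X)$ in a forest of $q$-open edges, whose roots are the atoms meeting $X$. Each atom has at most $\Delta s=2^\gamma$ children. Let $b(K)$ be the largest number of atoms in a subtree with top $K$ in which every atom has at most two children. If $b_1\ge b_2$ are the two largest values of $b$ among the children of $K$ (zero if absent), then $b(K)=1+b_1+b_2$. Since
\[1+b_1^\gamma+(2^\gamma-1)b_2^\gamma\le(1+b_1+b_2)^\gamma,\]
induction shows that $K$ has at most $b(K)^\gamma$ descendants, counting itself.

Let each atom keep only its edges to two children with the largest values of $b$. The forest falls apart into binary trees, and the tree with top $K$ has $b(K)$ atoms. Retain the trees whose top is a root or satisfies $b\ge2C_1s$, and let $m$ be the number of atoms in them. As $b$ increases towards the roots, the parent of a retained top is itself retained.

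The retained atoms are the marked atoms of a network on $X$. We use leaps within each tree. A top that is not a root is reached by at most $s$ steps through its parent atom. There are at most $m/(2C_1s)$ such tops, so the cost is at most $|X|+m/(2C_1)$. The weight is at least $m$, whence $m\le2C_1(|X|+Z(X))$.

Every atom that is not retained descends from a child $K$ of a retained atom with $b(K)<2C_1s$. Thus $|\Gamma_s(X)|\le sm\,(1+\Delta s(2C_1s)^\gamma)$.
\end{proof}

\section{Exponential tail of the number of essential edges}

In this section we prove Theorem~\ref{tail}. Until Section~\ref{sec one}, fix $p\in(p_c,1)$. Choose $I$ with $p$ in its interior, and then choose $a<p<q<1$ with $a\in I$ and $q-a\le\varepsilon_0$. Each class is a union of atoms.

\subsection{Short connections}\label{sec short}

\begin{lemma}\label{short}
For every $M$ there are $c_1>0$ and $N_0$ such that the following holds for all finite $X,X'\subset V$ and all $N\ge N_0$. Let $L=\bigcup_{x\in X}K(x)$ and $R=K_\infty\cup\bigcup_{x\in X'}K(x)$. With probability at most $e^{-MN}$, the sets $L,R$ are disjoint, $\cut(L,R)=N$, and
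\[\Pr(L\ncon R\text{ in }\omega_p\mid\omega_a)>e^{-c_1N}.\]
\end{lemma}
\begin{proof}
Condition on $L$ and $R$, and assume that they are disjoint with $\cut(L,R)=N$. Let $E_0$ be the finite set of edges with no endvertex in $L\cup R$. These edges are still $a$-open independently with probability $a$.

Let $\mathcal D$ be the event that there is a set $S$ with $L\subseteq S\subseteq V\setminus R$ such that, with at most $\eta N$ exceptions, the edges of $\partial S$ belong to $E_0$ and are $a$-closed. Give the edges outside $E_0$ fresh labels. On $\mathcal D$, all the exceptional edges are $a_0$-closed with conditional probability at least $(1-a_0/a)^{\eta N}$, and then $L\ncon R$ at parameter $a_0$. By Proposition~\ref{disc}, we can fix $\eta>0$ so that $\Pr(\mathcal D)\le e^{-cN}$ for all large $N$.

Let $t$ be an integer with $c(t-1)\ge M$. The \emph{defects} of a path are its $a$-closed edges. Take a maximal family of $L$--$R$ paths with at most $t$ defects each, no two of which share a defect. Suppose first that it has at least $\eta N/t$ members. Given $\omega_a$, they are $p$-open independently, each with probability at least $(p-a)^t$. So the conditional probability in the statement is at most $e^{-c_1N}$, where $c_1=(p-a)^t\eta/t$.

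Otherwise the set $F$ of their defects has size at most $\eta N$, and every $L$--$R$ path avoiding $F$ has more than $t$ defects. Let $S_i$ be the set of vertices reachable from $L$ by a path that avoids $F$ and has at most $i$ defects. For $1\le i\le t-1$, an edge of $\partial S_i\setminus F$ joins $S_i\setminus S_{i-1}$ to $S_{i+1}\setminus S_i$. Such an edge is $a$-closed and lies in $E_0$, and these edge sets are disjoint for different $i$. Thus $\mathcal D$ occurs $t-1$ times disjointly. By the BK inequality this has probability at most $e^{-MN}$.
\end{proof}

\subsection{Landmarks}

The \emph{terminal atoms} are $K_\infty$ and the atoms meeting $T$. A \emph{route} is a sequence of distinct atoms from one terminal atom to another, with a chosen $q$-open edge between consecutive atoms, in which the atoms of any one class appear consecutively. Every essential edge is a chosen edge of some route, because the atoms of a class are connected by $p$-open edges.

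Let $\T$ be a set of atoms containing the terminal ones. A \emph{$\T$-link} is a segment of a route whose two end atoms belong to $\T$ and lie in different classes, and whose interior atoms do not belong to $\T$. A route never returns to a class that it has left. It follows that
\begin{equation}\label{links}
\begin{gathered}
\text{every essential edge lies on a $\T$-link, and}\\
\text{if $\T\subseteq\T'$, then every $\T'$-link is contained in a $\T$-link.}
\end{gathered}
\end{equation}
Each link has a \emph{trace}: a $q$-open path of $G$ between its end atoms that uses its chosen edges and has all its other vertices in the interior atoms. If an edge set $\Pi$ meets the trace and the interior atoms are $s$-small, then they all lie in $\Gamma_s(V(\Pi))$.

Fix a large constant $s_0$. It will be chosen last, and until then no constant depends on it. We construct a set $\T$ of \emph{landmarks} and a set $\mathcal S\supseteq\T$ of \emph{recorded} atoms. Initially both consist of the terminal atoms. In each round, let $s$ be the largest size of an interior atom of a $\T$-link. Stop if there is no such atom or if $s<s_0$. Otherwise choose a link with an interior atom $K^*$ of size $s$, and proceed as follows.
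\begin{enumerate}[(a)]
\item If this link has a recorded interior atom of size at least $s^{1/16}$, add one such atom to $\T$.
\item If not, then $K^*$ is unrecorded. Record the maximal run of consecutive unrecorded atoms of the link that contains $K^*$, and add $K^*$ to $\T$.
\end{enumerate}
The procedure terminates because $\Lambda$ is finite. By \eqref{links}, $s$ never increases. From now on $\T$ denotes the final set of landmarks.

Suppose that a set of atoms including $K_\infty$ is divided into groups. Its \emph{minimum cut} is a smallest edge set meeting every path between different groups, with ties broken by a fixed order. A minimum cut has no edge inside one of these atoms, since such an edge would be superfluous. So each of the inner atoms lies in a single cell, and each vertex of $K_\infty$ lies in an infinite cell. The cell of an atom outside the group of $K_\infty$ is contained in $\Lambda$, and is therefore finite. By Lemma~\ref{cells},
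\begin{equation}\label{union}
\text{a minimum cut is the union of the sets $\beta(S)$ over the cells $S$ of the inner atoms.}
\end{equation}

Let $\Pi$ be the minimum cut of $\T$, grouped by classes. Let $N^*$ be the maximum of $\cut(L,R)$ over all divisions of the classes into two sides, where $L$ and $R\supseteq K_\infty$ are the unions of the landmarks on the two sides. By Lemma~\ref{two sides}, $|\Pi|\le4N^*$.

\begin{lemma}\label{record}
There is $C_4\ge1$ such that the following holds if $s_0$ is large enough. Suppose that $n\ge k$, $N^*\le n$ and $Z(T)\le n$. Then
\begin{enumerate}[(i)]
\item the sum of $|K|^{1/8}$ over the inner landmarks is at most $C_4n$;
\item some member of $\F_{C_4n}(T)$ consists of one vertex from each inner landmark;
\item $V(\Pi')\in\F_{C_4n}(T)$ whenever $\Pi'$ is the minimum cut of a set of landmarks including $K_\infty$, grouped so that landmarks in the same class are in the same group.
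\end{enumerate}
\end{lemma}
\begin{proof}
We replay the procedure and build a network on $T$ with one marked node in each recorded inner atom. To start, mark one root in each inner terminal atom. Whenever a finite cell $S$ of $\Pi$ receives its first landmark, perform the jump along $\beta(S)$ from the node of that landmark. These jumps add at most $4|\Pi|$ nodes in total.

Consider a round of type (b). Suppose first that the run is preceded or followed by an interior atom of the link. That atom is recorded and has fewer than $s^{1/16}$ vertices. From its marked node we reach the adjacent atom of the run in at most $s^{1/16}$ steps. We mark the last node and cover the rest of the run by leaps.

Otherwise the run is the whole interior of the link. The end atoms of the link are landmarks in different classes, so they lie in different cells of $\Pi$, not both infinite. By Lemma~\ref{cells}, the trace contains an edge of a bond along which we have already jumped. One endvertex of this edge lies in an atom of the run, and there is a node at this vertex. We mark that node and cover the run by leaps in both directions.

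The atoms $K^*$ of the rounds of type (b) are distinct and have size at least $s_0$. Hence the network satisfies
\[\mathrm{cost}\le k+4|\Pi|+\sum|K^*|^{1/16}\le17n+s_0^{-1/16}\,\mathrm{weight}.\]
Also $\mathrm{weight}\le C_1(\mathrm{cost}+n)$, by the definition of $Z(T)$. If $s_0^{1/16}\ge2C_1$, then the weight, the cost and the size are all at most $Cn$. This gives (i) and (ii).

For (iii), note that $|\Pi'|\le|\Pi|\le4n$. By \eqref{union}, we can cover $V(\Pi')$ by further jumps from marked nodes, which add at most $4|\Pi'|$ nodes.
\end{proof}

\subsection{The cut is small}\label{sec small}

\begin{proposition}\label{cut tail}
If $s_0$ is large enough, then $\Pr(N^*\ge n)\le Ce^{-cn}$ for all $n$.
\end{proposition}
\begin{proof}
By \eqref{count} we can choose $M$ so that $|\F_{C_4N}(T)|^2e^{-MN}\le e^{-N}$ for all $N\ge1$. Let $c_1,N_0$ be given by Lemma~\ref{short}. Fix $N\ge\max(k,N_0)$, and write $\F=\F_{C_4N}(T)$. Since $\Pr(Z(T)>N)\le2e^{-N}$, it suffices to bound the probability of the event
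\[\mathcal E=\{N^*=N,\ Z(T)\le N\}.\]
For integers $j,i\ge0$ put
\[s_j=s_0^{2^j},\qquad u_{j,i}=C_4N\,s_j^{-1/128}\,2^{-i}.\]
We only use the finitely many pairs $(j,i)$ with $u_{j,i}\ge1$.

\medskip\noindent\textbf{Histories.}
Given $\omega_a$, a \emph{history} consists of the following data. For each pair $(j,i)$ there are three sets $\mathcal L_{j,i},\mathcal R_{j,i},\mathcal Y_{j,i}$, each of at most $u_{j,i}$ inner atoms. In addition, the set $\T'$ of all terminal atoms and all members of the $\mathcal Y_{j,i}$ is divided into two sides, with unions $L$ and $R\supseteq K_\infty$. We require that
\begin{enumerate}[(H1)]
\item $\mathcal L_{j,i}$ and $\mathcal R_{j,i}$ are disjoint, and consist of terminal atoms and members of sets $\mathcal Y_{j',i'}$ with $j'>j$;
\item the set $X_{j,i}$ of endvertices of the minimum cut between $\mathcal L_{j,i}$ and $\mathcal R_{j,i}\cup\{K_\infty\}$ belongs to $\F$;
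\item some member of $\F$ consists of one vertex from each inner atom of $\T'$, and $\cut(L,R)=N$.
\end{enumerate}
These conditions depend only on $\omega_a$. A history is \emph{realised} if, for all $(j,i)$, every atom of $\mathcal Y_{j,i}$ lies in $\Gamma_{s_{j+1}}(X_{j,i})$. It is \emph{split} if $L\ncon R$ in $\omega_p$.

We claim that on $\mathcal E$ some history is both realised and split. Let \emph{stage $j$} consist of the rounds with $s_j\le s<s_{j+1}$. Let $\T_{j+1}$ be the set of landmarks after all rounds with $s\ge s_{j+1}$. A landmark added in stage $j$ has size at least $s_j^{1/16}$. So there are at most $u_{j,0}$ of these, by Lemma~\ref{record}(i). By \eqref{links}, each is an interior atom of a $\T_{j+1}$-link, and all interior atoms of such a link are $s_{j+1}$-small. Fix one such link for each of them.

We distribute these landmarks into $\mathcal Y_{j,0},\mathcal Y_{j,1},\dots$ as follows. At step $i$, divide the classes into a left and a right side, with the outer class on the right, so as to separate the two ends of the links of at least half of the remaining landmarks. This is possible because a random division does so on average. These landmarks form $\mathcal Y_{j,i}$. The left ends of their links form $\mathcal L_{j,i}$, and the inner right ends form $\mathcal R_{j,i}$. At most $u_{j,i}$ landmarks remain before step $i$, so the size constraints hold and none is left over.

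Finally, divide $\T'=\T$ in a way that attains $N^*$. Condition (H1) holds by construction, and (H2) and (H3) follow from Lemma~\ref{record}. The minimum cut in (H2) meets the traces of the links used for $\mathcal Y_{j,i}$, so the history is realised. It is split because no class has landmarks on both sides. This proves the claim.

\medskip\noindent\textbf{Counting realised histories.}
Let $H$ be the number of realised histories, and put
\[Z^*=\max_{X\in\F}Z(X),\qquad \delta=\sum_{j\ge0}s_j^{-1/128}\log^2s_j.\]
Then $\Ex e^{Z^*}\le2|\F|\le e^{CN}$, and $\delta\to0$ as $s_0\to\infty$. We may assume that $\sum u_{j,i}\le N$.

Choose the sets of a realised history in order of decreasing $j$. By (H1), $\mathcal L_{j,i}$ and $\mathcal R_{j,i}$ are chosen from a known pool of at most $2N$ atoms. They determine $X_{j,i}$. By (H2) and Lemma~\ref{region}, $\mathcal Y_{j,i}$ is then chosen from a known pool of at most $e^{C\log^2s_j}(N+Z^*)$ atoms. A pool of size at most $P$ has at most $(eP/u)^u$ subsets of size at most $u$, when $1\le u\le P$. The final division takes one bit per inner atom of $\T'$. Therefore
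\[\log H\le k+C\sum_{j,i}u_{j,i}\big(\log^2s_j+i+Z^*/N\big)\le k+C\delta\,(N+Z^*).\]
By Jensen's inequality, $\Ex H\le e^{k+C\delta N}$ once $\delta$ is small. We now fix $s_0$ so large that
\[\Ex H\le e^{k+c_1N/2}.\]

\medskip\noindent\textbf{Conclusion.}
Call $\omega_a$ \emph{good} if the event in Lemma~\ref{short} occurs for no pair $X,X'\in\F$. By the choice of $M$, it is good with probability at least $1-e^{-N}$. If it is good, then by (H3) each history is split with conditional probability at most $e^{-c_1N}$.

Given $\omega_a$, the labels of the $a$-closed edges are independent. A realised history stays realised when these labels are lowered, and a split history stays split when they are raised. By the Harris inequality the two events are negatively correlated. Summing over histories, we obtain
\[\Pr(\mathcal E)\le e^{-N}+e^{-c_1N}\,\Ex H\le e^{-N}+e^{k-c_1N/2}.\qedhere\]
\end{proof}

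\begin{proof}[Proof of Theorem~\ref{tail} for $p\in(p_c,1)$]
Let $n\ge k$. With probability at least $1-Ce^{-cn}$ we have $N^*\le n$, $Z(T)\le n$, and $Z(X)\le Cn$ for all $X\in\F_{C_4n}(T)$. This follows from Propositions~\ref{cut tail} and~\ref{network} and from \eqref{count}. In that case $V(\Pi)\in\F_{C_4n}(T)$ by Lemma~\ref{record}, so Lemma~\ref{region} gives $|\Gamma_{s_0}(V(\Pi))|\le Cn$.

Every essential edge lies on a $\T$-link. Since the procedure has stopped, the interior atoms of this link are $s_0$-small, and its trace meets $\Pi$. So the edge belongs to $\Pi$ or has an endvertex in $\Gamma_{s_0}(V(\Pi))$. Hence $|A(T)|\le Cn$.
\end{proof}

\subsection{The endpoint $q=1$}\label{sec one}

Here Peierls' argument suffices.

\begin{proof}[Proof of Theorem~\ref{tail} for $q=1$]
Write $A=A(T)$, and assume $A\ne\emptyset$. The multigraph $Q$ is now connected. Add to it a new vertex adjacent to all terminal classes. The edges at the new vertex lie in a single block (maximal $2$-connected subgraph), and the other edges of this block are exactly the essential ones. A self-avoiding path between two vertices of a block stays in the block. So distinct classes of the block are not joined in $G-A$. In particular, its inner classes lie in distinct finite cells of $A$.

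Build a skeleton on $T$ by jumping once along $\beta(S)$ for every finite cell $S$ of $A$ that contains a node, until no new jump is possible. Its size is at most $k+4|A|$. Call a class of the block \emph{reached} if it is outer or its cell contains a node. All terminal classes are reached.

Given $e\in A$, take a self-avoiding path of $Q$ through $e$ between terminal classes. Consider its shortest segment that contains $e$ and has reached ends. By Lemma~\ref{cells}, some edge $f$ of this segment lies in the bond of the cell of one of its ends. Both endvertices of $f$ are then positions of nodes, so both classes incident with $f$ are reached. This forces $f=e$.

Thus $V(A)\in\F_{k+4|A|}(T)$. By \eqref{count}, the set $A$ has at most $C^{k+n}$ possible values with $n$ edges. Essential edges are $p$-closed, so $\Pr(|A|=n)\le C^{k+n}(1-p)^n$. It remains to take $p$ close to $1$.
\end{proof}

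\section{Cluster repulsion and analyticity of $\chi^f$}

\begin{proof}[Proof of Theorem~\ref{repulsion}]
We may assume $p<1$. Take $q$ from Theorem~\ref{tail}, and let $T=\{o\}$. Condition on $\omega_p$, and suppose that $C_o\subseteq\Lambda$ and $\phi\ge n$. The edges counted by $\phi$ are $q$-open independently, with probability at least $q-p$, and those that are $q$-open are essential. So $|A(T)|\ge(q-p)n/2$ with conditional probability bounded away from $0$. Therefore $\Pr_p(C_o\subseteq\Lambda,\ \phi\ge n)\le Ce^{-cn}$. Now let $\Lambda\uparrow V$. The factor $C$ can be removed by decreasing $c$, because the probability in question is at most $1-\theta_o(p)<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (iii)]
Take $p,q$ as constructed in the proof of Theorem~\ref{tail}. The polynomials $\chi_\Lambda(t)=\sum_{x\in\Lambda}\Pr_t(x\in C_o\subseteq\Lambda)$ increase to $\chi^f(t)$ on $[0,1]$. As in Section~\ref{sec basic}, it suffices to bound them on some $\Omega_h$, uniformly in $\Lambda$.

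Let $U$ be the set of vertices joined to $o$ by a $q$-open path avoiding the outer class. Apply \eqref{poly} to the term of $x$, with $T=\{o,x\}$. The sum in \eqref{poly} vanishes unless $x\in U$. So H\"older's inequality gives, for $0<\delta<1$ and $z\in\Omega_h$,
\[|\chi_\Lambda(z)|\le\sum_{x\in\Lambda}\big(\Ex e^{h|A(\{o,x\})|/\delta}\big)^{\delta}\,\Pr(x\in U)^{1-\delta}.\]
The first factor is bounded uniformly in $x$ when $h/\delta$ is small. It remains to bound $\sum_x\Pr(x\in U)^{1-\delta}$ for some $\delta$.

We claim that there are a random integer $Y\ge2$ with $\Pr(Y\ge n)\le Ce^{-cn}$, and deterministic sets $V_n$ with $|V_n|\le C^n$, such that $U\subseteq V_Y$ and $|U|\le e^{C\log^2Y}$.

If $q<1$, take $Y=2+\lceil Z(\{o\})\rceil$. For $x\in U$, there is a network of cost $1$ that leads from $o$ to $K(x)$ by leaps. Its weight is at most $C_1Y$. Hence $\{x\}\in\F_{CY}(\{o\})$, so we can take $V_n=\bigcup\F_{Cn}(\{o\})$. Moreover $|K(x)|\le(C_1Y)^8$, so Lemma~\ref{region} bounds $|U|$.

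If $q=1$ and $U\neq\emptyset$, then $\partial U$ is $p$-closed and contains a bond around $o$ that encloses $U$. Let $Y$ be $2$ plus the size of this bond (and $Y=2$ if $U=\emptyset$). Let $V_n$ be the union of the sets enclosed by bonds around $o$ with at most $n$ edges. The claim then follows from Theorem~\ref{EST} and \eqref{iso}, for $p$ close to $1$.

By the claim and concavity,
\[\sum_x\Pr(x\in U)^{1-\delta}\le\sum_n\sum_{x\in V_n}\Pr(x\in U,\,Y=n)^{1-\delta}\le\sum_n|V_n|^{\delta}\Big(e^{C\log^2n}\,\Pr(Y=n)\Big)^{1-\delta}.\]
For small $\delta$ this is bounded uniformly in $\Lambda$.
\end{proof}

\section{Appendix: disconnecting two sets}

We prove Proposition~\ref{disc}. The argument is that of \cite{DERST}, with the set $R$ in the role of infinity.

We may assume $t<1$. Choose $t'\in(p_c,t)$ so close to $t$ that the number $\eta$ defined by $(1-t')(1-\eta)^3=1-t$ is at most $\min(t',1/2)$. Let $\omega$ be percolation with parameter $t'$, and let $\xi,\zeta,\psi$ be percolations with parameter $\eta$, all independent. Their union has law $\Pr_t$. Put $\omega'=\omega\cup\xi\cup\zeta$. For $S\subseteq V\setminus R$, let $\Psi(S)$ be the number of edges between $S$ and the set of vertices joined to $R$ by $\omega'$-open paths in $G-S$.

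\begin{lemma}\label{touch}
There is $c>0$, independent of $S$ and $R$, such that $\Pr(\Psi(S)\ge u)\ge(1-\eta/2)^u$ for all integers $0\le u\le c\cut(S,R)$.
\end{lemma}
\begin{proof}
Let $\varepsilon=\eta/8$ and $\gamma=\log(1-\eta)/\log(1-t')\in(0,1]$, and choose $\delta$ with $\delta^\gamma=\varepsilon$. By quasi-transitivity there is $r\ge2$ with $\Pr_{t'}(B(v,r-1)\con\infty)\ge1-\delta^2$ for all $v$. Let $b$ bound the numbers of vertices and of edges in a ball of radius $r$. Choose $m$ with $(1-\eta^b)^m\le\varepsilon$, and put $c=1/(\Delta b^2m+1)$.

We work in $H=G-S$. Starting from $K=R$, we grow a set $K$ whose vertices are joined to $R$ by $\omega'$-open paths in $H$. We also keep a set $D$, initially empty. At all times, $\omega$ has been revealed only on edges incident with $K$, $\xi$ only on edges inside $K$, and $\zeta$ only on edges inside $D$. Each round adds at most $bm$ vertices to $D$. We shall show that, with conditional probability at least $1-\eta/2$, a round increases the number of edges between $K$ and $S$. We stop at the first failure, or when this number reaches $u$. The lemma then follows.

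So suppose that there are fewer than $u$ edges between $K$ and $S$. Let $W$ be the set of vertices of $H-K$ adjacent to $S$. For a vertex set $B$ of $H$, consider two increasing events:
\begin{itemize}
\item $\mathcal A(B)$: an open path in $H-K$ joins $B\setminus K$ to $W$;
\item $\mathcal B(B)$: an open path in $H$ joins $B$ to $K$.
\end{itemize}
Paths of length $0$ are allowed. Call an event \emph{likely} if it has $\Pr_{t'}$-probability at least $1-\delta$. For every vertex $v$ of $H$, the union of the two events for $B=B_H(v,r-1)$ has probability at least $1-\delta^2$. Indeed, either this ball meets $W\cup K$, or it equals $B(v,r-1)$ and every infinite path from it visits $W\cup K$ before any visit to $S$. By the Harris inequality, one of the two events is likely.

Let $D'$ be any set of at most $bmu$ vertices. Delete the edges between $K$ and $S$, and all edges incident with a vertex within distance $r$ of $D'$. This removes fewer than $(\Delta b^2m+1)u\le\cut(S,R)$ edges. So there is a $W$--$K$ path in $H$ at distance more than $r$ from $D'$. For the ball around its first vertex $\mathcal A$ is certain, and for the ball around its last vertex $\mathcal B$ is certain. Let $v$ be its last vertex for which $\mathcal A(B_H(v,r-1))$ is likely. Then both events are likely for $B_H(v,r)$, and this ball avoids $D'$.

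Applying this $m$ times, we find $m$ disjoint balls of $H$ that avoid $D$ and for which both events are likely. Reveal $\zeta$ inside them and add them to $D$. With probability at least $1-\varepsilon$, one of them, say $B$, is entirely $\zeta$-open. Reveal the set $K'$ of vertices joined to $B\setminus K$ by $\omega$-open paths in $H-K$. With probability at least $1-\delta\ge1-\varepsilon$, it meets $W$.

If $B$ meets $K$, then all of $K'$ is joined to $K$ in $\omega'$. Otherwise let $\nu$ be the number of edges between $K'$ and $K$, and reveal $\xi$ on them. As $\mathcal B(B)$ is likely, $\Ex(1-t')^\nu\le\delta$. By Jensen's inequality, all these edges are $\xi$-closed with probability $\Ex(1-\eta)^\nu\le\delta^\gamma=\varepsilon$. If one of them is $\xi$-open, then again all of $K'$ is joined to $K$.

So with probability at least $1-3\varepsilon\ge1-\eta/2$ we may replace $K$ by $K\cup K'$, and this creates a new edge to $S$.
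\end{proof}

\begin{proof}[Proof of Proposition~\ref{disc}]
Let $u=\lfloor c\cut(L,R)\rfloor$, and let $S$ be the set of vertices joined to $L$ in $\omega'\cup\psi$. Let $\mathcal E$ be the event that $S\cap R=\emptyset$ and $\Psi(S)\ge u$. Revealing $S$ involves only edges incident with $S$, and $\cut(S,R)\ge\cut(L,R)$ when $S$ avoids $R$. So Lemma~\ref{touch} gives
\[\Pr(\mathcal E)\ge(1-\eta/2)^u\,\Pr_t(L\ncon R).\]

Now reveal in the opposite order. First reveal $\omega'$, and let $K$ be the set of vertices joined to $R$ in it. Then reveal $\psi$ on the edges not incident with $K$, and let $S'$ be the set of vertices joined to $L$ in $G-K$ by edges of $\omega'\cup\psi$. On $\mathcal E$ we have $S'=S$, there are at least $u$ edges between $S'$ and $K$, and all of them are $\psi$-closed. Hence $\Pr(\mathcal E)\le(1-\eta)^u$. Comparing the two bounds proves (i).

For (ii), apply (i) with $L=W$ and $R=V\setminus\Lambda$, and let $\Lambda\uparrow V$. The factor $2$ can be removed by decreasing $c$, since $\Pr_t(W\ncon\infty)\le1-\min_x\theta_x(t)<1$ for non-empty $W$.
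\end{proof}

\end{document}
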